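\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\bG}{\mathbf{G}}\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}\newcommand{\bU}{\mathbf{U}}
\newcommand{\bB}{\mathbf{B}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\fB}{\mathfrak{B}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\GG}{\mathrm{G}\Gamma}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\pr}{pr}
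\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\let\la=\lambda\let\ga=\gamma\let\ka=\kappa\let\veps=\varepsilon

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Rouquier's conjecture for principal blocks]{Derived equivalences for principal blocks\\ with an abelian hyperfocal subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\ge5$ be a prime and $N$ a normal subgroup of a finite group $G$ with
an abelian Sylow $\ell$-subgroup $Q$. We show that the principal blocks of $G$
and $N_G(Q)$ are derived equivalent, unless $N$ involves $\PSL_2(\ell^n)$ with
$n>1$ or, for $\ell\le11$, one of finitely many further simple groups as a
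composition factor. The quotient $G/N$ is arbitrary. This gives Rouquier's
extension of Brou\'e's conjecture to non-abelian defect groups for these
blocks. The main step is a Deligne--Lusztig tilting complex on which all
automorphisms act, including those of $\ell$-power order.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, $\ell$ a prime and $B_0(G)$ the principal block of
$G$ over a large enough $\ell$-adic ring $\cO$. Alperin's weight conjecture
computes the number of simple modules of a block from normalisers of
$\ell$-subgroups. Sp\"ath \cite{Sp13} reduced it to a condition on simple
groups, whose core is a bijection compatible with automorphisms. Feng and Malle
\cite{FM} verified this condition for type $\mathsf C$ and $\ell=2$ by passing
to principal blocks, and a proof of the numerical conjecture for all groups has
been announced in \cite{OAI}. These results count simple modules. They do not
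compare module categories.

For abelian defect groups such a comparison is predicted by Brou\'e
\cite{Br90}. Rouquier \cite[Appendix~A.2]{Ro01} extended the prediction to a
class of non-abelian defect groups. The \emph{hyperfocal subgroup} of $B_0(G)$
is a Sylow $\ell$-subgroup $Q$ of $O^\ell(G)$, and his conjecture says:
$$B_0(G)\text{ and }B_0(N_G(Q))\text{ are derived equivalent whenever $Q$ is abelian.}$$
Brou\'e's conjecture is known for cyclic defect groups \cite{Ro98}, for
symmetric, alternating and general linear groups \cite{CR08,Mar04}, and for
several classical groups at linear primes \cite{DVV}. For groups of Lie type in
general, the obstacle is a vanishing property of the cohomology of
Deligne--Lusztig varieties (see \cite{Ro22}); recent work on this is due to Eteve
\cite{Et26}. The evidence for Rouquier's extension mostly concerns characters
and cyclic hyperfocal subgroups \cite{HKK,Wa14}.

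We count the Tits group among the sporadic groups. Our main result is as
follows.

\begin{mainthm}\label{main}
Let $\ell\ge5$, let $N\unlhd G$ be finite groups, and assume that $N$ has an
abelian Sylow $\ell$-subgroup $Q$. Assume that no composition factor of $N$ is
$\PSL_2(\ell^n)$ with $n>1$, or a sporadic group with non-cyclic Sylow
$\ell$-subgroups. Then $B_0(G)$ and $B_0(N_G(Q))$ are derived equivalent.
\end{mainthm}

Nothing is assumed about $G/N$, so the defect group may have any $\ell$-group as
a quotient. The condition on sporadic groups is empty for $\ell\ge13$. The case
$N=G$ is Brou\'e's conjecture, and $N=O^\ell(G)$ gives:

\begin{maincor}
Rouquier's conjecture holds for $B_0(G)$ if $\ell\ge13$ and $G$ has no
composition factor $\PSL_2(\ell^n)$ with $n>1$. It also holds for every $G$ and
$\ell\ge5$ if the hyperfocal subgroup is cyclic.
\end{maincor}

In these cases the two blocks have isomorphic centres, equally many simple
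modules, and equally many characters of each height. We do not treat
non-principal blocks, the primes $2$ and $3$, or the excluded composition
factors.

Theorem~\ref{main} rests on an equivariant statement for simple groups, which we
call condition (E) and formulate in \S\ref{sec:red}.

\begin{mainthm}\label{lie}
Let $\ell\ge5$. Every simple group of Lie type in characteristic $p\ne\ell$ with
non-trivial abelian Sylow $\ell$-subgroups satisfies condition {\rm(E)}.
\end{mainthm}

The proof has two parts. First we bound the endomorphisms of a Deligne--Lusztig
complex. They form a twisted trace on the Hecke category, a point of view
developed in \cite{Et24}. We construct a semi-orthogonal decomposition of that
category from the braids of straight segments in the complexified reflection
representation. Its pieces are permuted by the relevant periodic braid, so only
the fixed pieces contribute. The braids of segments are the Mikado braids of
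\cite{DG17}, and the construction is modelled on Stokes filtrations of irregular
connections. The choice of parabolic subgroups by eigenvectors, and the cyclic
shifts between them, come from \cite{BMi97,DM14}.

Secondly, we make all automorphisms act. On the usual variety a field
automorphism acts only as an endomorphism of infinite order, and Clifford theory
cannot correct this when its order is divisible by $\ell$. We therefore restrict
scalars, a device used in \cite{Di99,Ru22}. This gives a different variety on
which the field automorphisms of $\ell$-power order act as a finite group. The
remaining automorphisms are handled by the Brauer construction, following
\cite{Mar96,Ro98}.

Notation is fixed in \S\ref{sec:prel}, and \S\ref{sec:red} reduces
Theorem~\ref{main} to condition (E). The decomposition is constructed in
\S\ref{sec:braids} and applied in \S\ref{sec:trace}. The equivariant complex is
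built in \S\ref{sec:final}, where both theorems are proved.

\section{Preliminaries}\label{sec:prel}

\subsection{General notation}
Let $\cO$ be the ring of integers in a large finite extension of
$\mathbb Q_\ell$, with residue field $k$. Complexes of modules are bounded and
finitely generated. Bimodules are viewed as modules for a direct product, and
$\Br_R$ is the Brauer construction at an $\ell$-subgroup $R$. Let $D\le H$ be an
$\ell$-subgroup, and let $X,X'$ be complexes of $\ell$-permutation
$\cO[H\times D]$-modules whose vertices are $(H\times1)$-conjugate to subgroups
of $\Delta D$. Then (cf.\ \cite[Lemma~4.2]{Ri96}; it suffices to check on
transitive bisets)
\begin{equation}\label{eq:br}
\begin{split}
\Br_{\Delta D}\Hom^\bullet_{\cO H}(X,X')&\cong
 \Hom^\bullet_{kC_H(D)}(\Br_{\Delta D}X,\Br_{\Delta D}X'),\\
\Br_D(k\otimes_{\cO H}X)&\cong k\otimes_{kC_H(D)}\Br_{\Delta D}X.
\end{split}
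\end{equation}

In a triangulated category, $\langle\,\cdot\,\rangle$ denotes the thick
subcategory generated by some objects. An isomorphism \emph{modulo} these
objects is an isomorphism in the Verdier quotient.

\subsection{Reductive groups}
Let $\bG$ be connected reductive in characteristic $p\neq\ell$, with a Steinberg
endomorphism $F$. We assume that $F$ acts on the real cocharacter space of each
$F$-stable torus as $q\phi$, with $q>1$ real and $\phi$ of finite order. Fix a
root of unity $\zeta=e^{-i\vartheta}$ with $0\le\vartheta\le\pi$.

Let $\bT$ be an $F$-stable maximal torus. Call $\la\in Y(\bT)\otimes\CC$
\emph{admissible} if every root $\alpha$ with $\re\alpha(\la)=0$ has
$\alpha(\la)=0$. Then $\re\la$ defines a parabolic subgroup
$\bP_\la=\bL_\la\bU_\la$. If $\phi\la=\zeta\la$, then $\bL=\bL_\la$ is
$F$-stable and $F(\bP_\la)=\bP_{\zeta\la}$. We then call $\bL$
\emph{$\zeta$-split} and put
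$$\bY_\la=\{g\bU_\la\mid g^{-1}F(g)\in\bU_\la F(\bU_\la)\}.$$
This is a smooth $(\bG^F,\bL^F)$-variety, and $\bL^F$ acts freely. Let
$\mathsf E$ be the $\zeta$-eigenspace of $\phi$ in
$Y(Z^\circ(\bL))\otimes\CC$. We call $\bL$ \emph{minimal} if $\mathsf E$
contains all $\zeta$-eigenvectors of all $F$-stable maximal tori of $\bL$.

For a variety $\bY$ with a finite group action, $\GG_c(\bY)$ is Rickard's
complex \cite{Ri94,Ro02}. It represents $\RG_c(\bY,\cO)$, and its terms are
summands of permutation modules induced from point stabilisers. Up to homotopy
it is invariant under equivariant universal homeomorphisms, and
$\Br_R\GG_c(\bY)\simeq k\otimes\GG_c(\bY^R)$. By \cite[\S3.A]{BDR}, an
$\ell$-subgroup of $\bG^F\times\bL^F$ with a fixed point on $\bY_\la$ is
$(\bG^F\times1)$-conjugate into $\Delta\bL^F$. Moreover
$\bY_\la^{\Delta D}=\bL^F$ if $D\le\bL^F$ is an $\ell$-subgroup with
$C_\bG(D)=\bL$.

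\subsection{Some notation and conventions for the Hecke category}
Fix an $F$-stable pair $\bT\le\bB$, with Weyl group $W$, length function $l$ and
braid group $\fB$. For a set $I$ of simple roots we have $W_I$, $\fB_I$, $\bP_I$
and the longest element $w_I$. The longest element of $W$ is $w_0$.

Let $\cH=D^b_c(\bB\backslash\bG/\bB,k)$. We write convolution as juxtaposition,
with unit $\one$, and $\Delta_x,\nabla_x$ for the standard and costandard
perverse sheaves. Let $\cH_I$ consist of the objects supported on $\bP_I$, and
let $\pr_I:\cH\to\cH_I$ be restriction. We use the following standard facts (see
\cite[Ch.~7]{Ac21}).
\begin{enumerate}[(H1)]
\item The $\Delta_s$ satisfy the braid relations and $\Delta_s^{-1}=\nabla_s$,
so we identify braids with invertible objects. Reduced words give $\Delta_x$ and
$\nabla_x$. There is a map $\Delta_s\to\nabla_s$ with cone in
$\langle\one\rangle$.
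\item A word with $n$ letters $\Delta_s^{\pm1}$ is supported on cells of length
at most $n$. A \emph{signed lift} of $x$, that is, a reduced word for $x$ with
arbitrary signs, is isomorphic to $\Delta_x$ modulo the $\Delta_y$ with $y<x$.
Hence signed lifts, one for each cell of a closed union of cells, generate the
objects supported there.
\item The functor $\pr_I$ is $\cH_I$-bilinear and left adjoint to the inclusion.
If $z$ vanishes on the cells in $u^{-1}W_I$, then $\pr_I(\Delta_uz)=0$. Also
$\Hom(\Delta_x,\Delta_y[n])=0$ unless $x\le y$.
\end{enumerate}

\section{Simple groups and an equivariant criterion}\label{sec:red}

Let $S$ be a non-abelian simple group with an abelian Sylow $\ell$-subgroup
$D\neq1$, and put $A_D=N_{\Aut(S)}(D)$. The group $S\rtimes A_D$ contains
$S\rtimes N_S(D)$. We identify the latter with $S\times N_S(D)$ by
$(s,h)\mapsto(sh,h)$, so that $1\rtimes D=\Delta D$.

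We say that $S$ satisfies \emph{condition} (E) if there is a complex $X$ of
$\ell$-permutation $\cO[S\rtimes A_D]$-modules such that:
\begin{enumerate}[(1)]
\item the terms of $X$ are $(B_0(S),B_0(N_S(D)))$-bimodules, projective on both
sides, and $X$ induces a derived equivalence between these blocks;
\item the total cohomology of $\Br_D(k\otimes_{\cO S}X)$ has dimension one.
\end{enumerate}

The next argument follows Marcus \cite{Mar96}. No condition on $G/N$ is needed.

\begin{prop}\label{prop:red}
Let $N\unlhd G$ have an abelian Sylow $\ell$-subgroup $Q$. If all non-abelian
composition factors of $N$ of order divisible by $\ell$ satisfy {\rm(E)}, then
$B_0(G)$ and $B_0(N_G(Q))$ are derived equivalent.
\end{prop}

\begin{proof}
Factoring out $O_{\ell'}(G)$ changes neither block, so let $O_{\ell'}(G)=1$. By
a consequence of the classification \cite[\S5]{FH93}, $O^{\ell'}(N)$ is the
direct product of an abelian $\ell$-group and a product
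$M=S_1\times\dots\times S_n$ of non-abelian simple groups. Both factors are
normal in $G$, so $N_G(Q)=N_G(Q\cap M)$. Thus we may assume $N=M$. Put
$H=N_G(Q)$ and $D_i=Q\cap S_i$. Then $G=MH$.

Choose complexes $X_i$ as in (E), the same one for isomorphic factors. After a
shift and a twist by a linear character of $A_{D_i}$, the cohomology in (2) is
the trivial module in degree $0$. The character is trivial on
$O_{\ell'}(N_{S_i}(D_i))$, so (1) is preserved. The group $H$ acts on $M$ through
a product of wreath products of the $A_{D_i}$. Hence, with the Koszul sign rule,
$X=\bigotimes_iX_i$ is a complex for
$$M\rtimes H\cong\{(g,h)\in G\times H\mid gM=hM\}.$$
It induces a derived equivalence between $B_0(M)$ and $B_0(N_M(Q))$. Let $b$ and
$c$ be the idempotents of these blocks.

Let $\widehat X$ be the complex induced to $G\times H$. Then
$\widehat X\cong\cO G\otimes_{\cO M}X\cong X\otimes_{\cO N_M(Q)}\cO H$. So the map
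$\cO Hc\to\End^\bullet_{\cO G}(\widehat X)$ is induced from the corresponding map
for $X$, and is a quasi-isomorphism. The same holds on the other side. Thus
$\widehat X$ induces a derived equivalence between $\cO Gb$ and $\cO Hc$.

It remains to match the principal blocks. The complex
$Z=k\otimes_{\cO G}\widehat X=\bigotimes_i(k\otimes_{\cO S_i}X_i)$ consists of
$\ell$-permutation $kH$-modules, and the cohomology of $\Br_Q(Z)$ is the trivial
module. The dimension of an $\ell$-permutation module is congruent modulo $\ell$
to that of its Brauer quotient. So the component of $Z$ in $B_0(H)$ has Euler
characteristic $1$ modulo $\ell$ and is not acyclic. Hence $B_0(G)$ corresponds
to $B_0(H)$.
\end{proof}

\begin{lem}\label{lem:known}
Let $\ell\ge5$. Condition {\rm(E)} holds for alternating groups of degree at
least $7$ with non-trivial abelian Sylow $\ell$-subgroups, for sporadic groups
with non-trivial cyclic Sylow $\ell$-subgroups, and for $\PSL_2(\ell)$.
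\end{lem}

\begin{proof}
Here $S$ has index at most $2$ in $\Aut(S)$. In each case a splendid Rickard
complex for $B_0(S)$ and $B_0(N_S(D))$ is known which extends to
$S\rtimes A_D$. For cyclic $D$ this is Rouquier's complex, see \cite{Ro98} and
\cite[\S5]{Mar96}. For alternating groups it is the identity component of the
$\mathbb Z/2$-graded complex for the symmetric group in \cite{Mar04}. By
\cite[Thm.~4.1]{Ri96}, $\Br_{\Delta D}X$ induces a derived self-equivalence of
the principal block of $kC_S(D)$, which is the local algebra $kD$. So it is a
shifted invertible bimodule, and (2) follows from \eqref{eq:br}.
\end{proof}

\section{Action of Frobenius on straight braids}\label{sec:braids}

\subsection{Braids of paths}
Let $V=Y(\bT)\otimes\RR$, with a $W\langle\phi\rangle$-invariant inner product
and dominant chamber $\mathsf C$. We may add to $V$ a summand on which $W$ acts
trivially. \emph{Walls} are the root hyperplanes in $V$. A point of $V_\CC$ is
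\emph{regular} if no root vanishes on it. The \emph{length} of a path in
$V_\CC\setminus\{0\}$ is the length of its radial projection to the unit sphere,
and $\angle$ is the corresponding distance. Points are freely rescaled by
positive reals.

Let $\ga$ be a generic regular path with admissible end points. Whenever $\re\ga$
passes from $x\mathsf C$ to $xs\mathsf C$, let $\alpha$ be the root of that wall
which is positive on $x\mathsf C$. Record $\Delta_s$ if $\im\alpha(\ga)>0$ at
that moment, and $\nabla_s$ otherwise. The product $\beta(\ga)\in\fB$ depends
only on the homotopy class of $\ga$ \cite{De72}. It is multiplicative,
$W$-invariant and $\phi$-equivariant. Let $n(\ga)$ be the number of letters. A
segment gives a signed lift of the relative position of its end chambers. The
rotation $e^{i\theta}v$, with $\theta$ increasing, gives only letters $\Delta_s$.

Now let $\ga$ be a path with admissible end points and constant stabiliser in
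$W$. Put $\beta(\ga)=\beta(\ga+\veps\eta)$, with $\eta\in V$ regular and
$\veps>0$ small. This does not depend on $\eta$, since the stabiliser permutes
its own chambers transitively. A thin tube around $\ga$ meets only the root
hyperplanes containing $\ga$, and is a product. This gives:
\begin{enumerate}
\item[(T)] If the real parts of the end points lie in facets of types $J$ and
$J'$, then $\beta(\ga)$ conjugates the generators of $\fB_{J'}$ to those of
$\fB_J$. Every regular path close to $\ga$ has its braid in $\fB_J\beta(\ga)$.
\end{enumerate}

\begin{lem}\label{lem:straight}
Let $a,b$ be regular admissible points such that all segments $[a,yb]$,
$y\in W$, are regular. Let $\ga$ be a regular polygonal path from $a$ to $b$
with admissible vertices and of length less than $t\le\pi$. Then
$\beta(\ga)\cong\beta[a,b]$ modulo the $\beta[a,yb]$ with $\angle(a,yb)<t$ and
$n[a,yb]<n(\ga)$.
\end{lem}

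\begin{proof}
Use induction on $n(\ga)$, and put the inner vertices in general position. Let
$\ga_r$ consist of $[a,\ga(r)]$ followed by the rest of $\ga$. This deforms $\ga$
to $[a,b]$. Each $\ga_r$ has length less than $t$, and $n(\ga_r)\le n(\ga)$.

The braid changes at finitely many $r$, where $[a,\ga(r)]$ meets a hyperplane
$\alpha=0$ at a point whose real part lies on no other wall. There one letter
changes sign. By (H1), the two braids are isomorphic modulo the word obtained by
deleting this letter. That word is the braid of the path which follows $\ga_r$ to
just before the hyperplane and then continues along $s_\alpha\ga_r$. This path
goes from $a$ to $s_\alpha b$, has length less than $t$, and has fewer than
$n(\ga)$ letters. Induction applies to it.
\end{proof}

\subsection{A semi-orthogonal decomposition}\label{ss:sod}
Fix $I$. Let $\la,\nu\in V_\CC$ be admissible unit vectors whose real parts are
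dominant with stabiliser $W_I$. For $x\in W$ put
$$f(x)=\langle x\nu,\la\rangle,\qquad t(x)=\angle(\la,x\nu),\qquad
p_x(z)=\la+z\,x\nu\quad(z\in\CC).$$
The Hermitian product is linear in the first variable, so
$\cos\angle(\la,e^{i\theta}x\nu)=\re(e^{i\theta}f(x))$. We call $t(x)$ the
\emph{level} of $x$. Let $\Theta$ be the set of arguments in $[0,\pi]$ of the
non-zero numbers $-\alpha(\la)/\alpha(x\nu)$. We assume:
\begin{enumerate}[(G1)]
\item $|f(x)|<1$ for all $x$, and $t(x)=t(y)$ implies $f(x)=f(y)$;
\item $0,\pi\notin\Theta$, and $e^{i\theta}\nu$ is admissible for
$\theta\in\Theta$.
\end{enumerate}

Let $\delta>0$ be small and $\theta\in[0,\pi]\setminus\Theta$. Consider the path
in $\CC$ which goes along the arc from $\delta$ to $\delta e^{i\theta}$, then
radially to $\delta^{-1}e^{i\theta}$, and back along the arc to $\delta^{-1}$.
Its image under $p_x$ has constant stabiliser $W_I\cap xW_Ix^{-1}$. Let
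$c_x^\theta$ be its braid. This is independent of $\delta$, is locally constant
in $\theta$, and depends only on $W_IxW_I$. Put
$$c_x=c_x^0,\qquad d_x=c_x^\pi .$$
Let $\Xi$ be the set of minimal double coset representatives. For $x\in\Xi$, the
braid $c_x$ is a signed lift of $x$, and $W_I\cap xW_Ix^{-1}=W_{J(x)}$ for some
$J(x)\subseteq I$.

\begin{lem}\label{lem:orth}
Let $x,y\in\Xi$ and $J=J(x)$.
\begin{enumerate}[\rm(a)]
\item $\pr_I(d_x^{-1}c_x)\cong\one$, and $\pr_I(d_x^{-1}hc_x)=0$ for all
$h\in\cH_I$ with $\pr_J(h)=0$.
\item If $t(y)\le t(x)$ and $y\ne x$, then $\pr_I(d_x^{-1}hc_y)=0$ for all
$h\in\cH_I$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $d_x^{-1}=\omega z\rho$, the three factors belonging to the large arc, the
segment from $-\delta^{-1}$ to $-\delta$, and the small arc. The large arc
crosses, once and positively, each wall not containing $\re x\nu$. The small arc
crosses, once and negatively, each wall containing $\re\la$ but not $\re x\nu$.
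Hence
$$\omega=\Delta_{w_Iw_0},\qquad
\rho=\nabla_{w_Iw_J}=\nabla_{w_I}\Delta_{w_J}.$$
Let $\cK$ consist of the objects vanishing on the cells in $w_0W_I$. It is stable
under $\cH_I$ on the right and under $\cH_{-w_0I}$ on the left. By (H3),
$\pr_I(\omega\cK)=0$.

(a) The path defining $z\rho c_x$ crosses each wall not containing $\re x\nu$
exactly once, and no other. So $z\rho c_x$ is a signed lift of $w_0w_I$. It is
therefore isomorphic to $\omega^{-1}$ modulo $\cK$, which gives the first claim.

The kernel of $\pr_J$ on $\cH_I$ is stable under $\cH_J$ and is generated by the
$\Delta_v$ with $v\in W_I\setminus W_J$. Since
$\nabla_{w_I}\Delta_v=\nabla_{w_Iv}$, the object $\rho h$ vanishes on the cells
in $w_IW_J$. So it lies in the subcategory generated by the $\Delta_u\cH_J$ with
$l(u)<l(w_Iw_J)$. Now $\cH_Jc_x\subseteq c_x\cH_I$ by (T), and the word
$z\Delta_uc_x$ has fewer than $l(w_0w_I)$ letters. Hence $z\rho hc_x\in\cK$.

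(b) We show that $z\cH_Ic_y\subseteq\cK$. By (H2), $\cH_I$ is generated by the
braids of slightly perturbed segments from $p_x(-\delta)$ to $vp_y(\delta)$, for
$v\in W_I$. For such a braid $h$, the product $zhc_y$ is the braid of a path
along the broken geodesic
$$-x\nu,\quad p_x(-\delta),\quad vp_y(\delta),\quad vy\nu .$$
This is obtained from the broken geodesic $-x\nu,\la,vy\nu$, of length
$\pi-t(x)+t(y)$, by cutting the corner at $\la$. If $t(y)=t(x)$ the corner is a
real one, as $vy\nu\ne x\nu$. So in all cases the length is less than $\pi-2\ka$
for some $\ka>0$.

Prolong the path to generic points $a$ and $b$ very close to $-x\nu$ and
$vy\nu$. This multiplies its braid by elements of $\fB_{-w_0I}$ on the left and
$\fB_I$ on the right. By Lemma~\ref{lem:straight}, the new braid lies in the
subcategory generated by the $\beta[a,y'b]$ with $\angle(a,y'b)<\pi-\ka$. Here
$y'b$ is not close to $x\nu$. So $\beta[a,y'b]$ is a signed lift of an element
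outside $w_0W_I$, and lies in $\cK$.
\end{proof}

\begin{lem}\label{lem:jump}
Let $\theta_0\in\Theta$, and let $\theta^-<\theta_0<\theta^+$ be close to
$\theta_0$. Then $c_x^{\theta^-}\cong c_x^{\theta^+}$ modulo the
$\cH_Ic_y^{\theta^+}\cH_I$ with
$\re(e^{i\theta_0}f(y))>\re(e^{i\theta_0}f(x))$.
\end{lem}

\begin{proof}
Put $\nu'=e^{i\theta_0}x\nu$ and $t=\angle(\la,\nu')$, so $0<t<\pi$. Choose
$\ka>0$ such that $\angle(\la,y\nu')<t$ implies $\angle(\la,y\nu')<t-2\ka$. Take
$\delta$ much smaller than $\ka$. The points $a_0=\la+\delta\nu'$ and
$b_0=\delta\la+\nu'$ are admissible by (G2), and they lie on the geodesic from
$\la$ to $\nu'$.

Choose generic points $a,b$ very close to $a_0+\veps\eta$ and $b_0+\veps\eta$.
Then $c_x^{\theta^\pm}=g\,\beta(\ga^\pm)\,g'$, where $g$ and $g'$ belong to the
two arcs and $\ga^\pm$ are paths from $a$ to $b$ with $n(\ga^\pm)=n[a,b]$. Their
lengths are as close to $\angle(a_0,b_0)$ as we wish. By
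Lemma~\ref{lem:straight}, the two braids are isomorphic modulo the
$g\,\beta[a,yb]\,g'$ with
$$n[a,yb]<n[a,b]\quad\text{and}\quad\angle(a_0,yb_0)\le\angle(a_0,b_0).$$
No wall through $\re b_0$ separates $\re a$ from $\re b$. So the first condition
forces $yb_0\neq b_0$. The second gives
$$\angle(\la,y\nu')\le\angle(\la,a_0)+\angle(a_0,yb_0)+\angle(b_0,\nu')\le t.$$
Equality would put $yb_0$ on the geodesic from $\la$ through $a_0$, at the point
$b_0$. Hence $\angle(\la,y\nu')<t-2\ka$.

Prolong $[a,yb]$ to a path of length less than $t-\ka$ from $a'$ to $yb'$, where
$a',b'$ are generic and extremely close to $\la$ and $e^{i\theta^+}x\nu$. A
second application of Lemma~\ref{lem:straight} reduces us to segments
$[a',y'b']$ with $\angle(\la,y'\nu')<t$. Such a segment runs along
$[\la,e^{i\theta^+}y'x\nu]$, whose interior has constant stabiliser because
$\theta^+\notin\Theta$. By (T), once the arcs are appended, its braid lies in
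$\fB_Ic_{y'x}^{\theta^+}\fB_I$.
\end{proof}

Let $\cA_{<t}$ be generated by the $\cH_Ic_y\cH_I$ with $t(y)<t$. Let $\cD_{>t}$
be generated by the $\cH_Id_y\cH_I$ with $t(y)>t$. Define $\cA_{\le t}$ and
$\cD_{\ge t}$ likewise.

\begin{prop}\label{prop:stokes}
Let $x\in\Xi$ and $t=t(x)$. Then $c_x\cong d_x$ modulo
$\cG=\langle\cA_{<t},\cD_{>t}\rangle$.
\end{prop}

\begin{proof}
For $0<\theta<\pi$ put
$$h_y(\theta)=\frac{\re\big(e^{i\theta}(f(y)-f(x))\big)}{\sin\theta}
=\re(f(y)-f(x))\cot\theta-\im(f(y)-f(x)).$$
By (G1), $h_y=0$ if $t(y)=t$. Otherwise $h_y$ is strictly monotone. It tends to
$+\infty$ at $0$ if $t(y)<t$, and at $\pi$ if $t(y)>t$.

Let $\Omega$ be a component of $(0,\pi)\setminus\Theta$. We claim that
$c_y^\theta\in\cG$ for $\theta\in\Omega$ whenever $\sup_\Omega h_y>0$, and use
descending induction on this supremum. If it is infinite, then $c_y^\theta$ is
$c_y$ with $t(y)<t$, or $d_y$ with $t(y)>t$, and the claim holds. Otherwise it is
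attained at an end point $\theta_0\in\Theta$ of $\Omega$. On the component across
$\theta_0$ the supremum of $h_y$ is larger. The correction terms in
Lemma~\ref{lem:jump} have $h_{y'}(\theta_0)>h_y(\theta_0)$, so their suprema are
larger too. The claim follows by induction.

For $x$ itself, all correction terms have $h_y(\theta_0)>0$ and so lie in $\cG$.
Thus $c_x^\theta$ is constant modulo $\cG$.
\end{proof}

\begin{cor}\label{cor:E}
For $x\in\Xi$ of level $t$, there are an object $E_x\in\cA_{\le t}$ and maps
$c_x\to E_x\to d_x$ whose cones lie in $\cA_{<t}$ and $\cD_{>t}$ respectively.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:orth}(b) and (H3), $\Hom(\cA_{\le t},\cD_{>t})=0$ for all $t$.
By Proposition~\ref{prop:stokes},
$\langle\cA_{\le t},\cD_{>t}\rangle=\langle\cA_{<t},\cD_{\ge t}\rangle$. So this
category does not depend on $t$, and it is $\cH$ by (H2). Therefore $\cA_{<t}$,
$\cA_{\le t}\cap\cD_{\ge t}$ and $\cD_{>t}$ form a semi-orthogonal decomposition
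of $\cH$. The projection to the middle piece is exact and kills $\cG$. It thus
takes $c_x$ and $d_x$ to the same object $E_x$.
\end{proof}

\subsection{Action of Frobenius}\label{ss:frob}
Let $\bL=\bL_{\la_0}$ be $\zeta$-split. Conjugating, we may assume that
$\bP_{\la_0}=\bP_I=\bL\bU$ is standard, and that $\bL$ carries the Steinberg
endomorphism $F_L=\operatorname{ad}(\dot w)F$, where
$$w\phi(I)=I,\qquad w\phi\la_0=\zeta\la_0 .$$
We still write $\bL^F$ for its fixed points. The Deligne--Lusztig variety becomes
$\bY=\{g\bU\mid g^{-1}F(g)\in\bU\dot wF(\bU)\}$.

Add to $V$ a plane with orthonormal basis $e_1,e_2$. Let $\la$ and $\nu$ be the
normalisations of $e^{i\ka}\la_0+e_1$ and $e^{i\ka'}\la_0+e_2$, with $\ka,\ka'$
small and generic. Then (G1) and (G2) hold. The added plane does not affect any
braid, and we suppress it below.

The map $x\mapsto x^\natural=(w\phi)x(w\phi)^{-1}$ permutes the double cosets and
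preserves $f$. The path $e^{-i\theta}\la$, for $0\le\theta\le\vartheta\le\pi$,
crosses each wall at most once, and negatively. Its translate by a small dominant
vector goes from $\mathsf C$ to $w\mathsf C$. So its braid is $\nabla_w$, and the
same holds for $\nu$. Define a monoidal self-equivalence of $\cH$ by
$$\psi(z)=\nabla_w\,F_*(z)\,\nabla_w^{-1}.$$
It preserves $\cH_I$ and $\fB_I$, by (T).

\begin{lem}\label{lem:rot}
\begin{enumerate}[\rm(a)]
\item $\psi(c_x)\in\fB_Ic_{x^\natural}\fB_I$. If $x$ normalises $W_I$, then
$\psi(c_x)=c_{x^\natural}$.
\item If $\bL$ is minimal, then every double coset fixed by $\natural$ lies in
$N_W(W_I)$. There are $|N_{\bG^F}(\bL)/\bL^F|$ such double cosets.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The square $e^{-i\theta}p_{x^\natural}(s)$, with $0\le\theta\le\vartheta$ and
$\delta\le s\le\delta^{-1}$, has constant stabiliser. Its side $\theta=0$ has
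braid $c_{x^\natural}$. Its side $\theta=\vartheta$ is $w\phi\,p_x(s)$, with
braid $F_*(c_x)$. The other two sides run along $e^{-i\theta}\la$ and
$e^{-i\theta}x^\natural\nu$. By (T) their braids are $v_1\nabla_w$ and
$v_2\nabla_w$ with $v_1,v_2\in\fB_I$. If $x$ normalises $W_I$, they lie in the
same strata as these arcs, and $v_1=v_2=1$. Now
$v_1\nabla_wF_*(c_x)=c_{x^\natural}v_2\nabla_w$ gives the claim.

(b) If $x^\natural\in W_IxW_I$, then
$w\phi x\la_0=\zeta x^\natural\la_0\in\zeta W_Ix\la_0$. So $x\la_0$ is a
$\zeta$-eigenvector for some $F_L$-stable maximal torus of $\bL$. By minimality
it is fixed by $W_I$, and $x$ normalises $W_I$. Finally,
$(N_W(W_I)/W_I)^{w\phi}\cong N_{\bG^F}(\bL)/\bL^F$ by Lang's theorem.
\end{proof}

\section{Endomorphisms of Deligne--Lusztig complexes}\label{sec:trace}

We keep the notation of \S\ref{ss:frob} and prove the following bound.

\begin{thm}\label{thm:bound}
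Assume that $\bL$ is minimal and that $\bL^F=D\times L'$, where $D\le Z(\bL)$ is
an $\ell$-group and $L'$ is an $\ell'$-group. Put $\overline\bY=\bY/L'$. Then
$$\RG_c(\overline\bY,k)\otimes^{\mathbb L}_{k\bG^F}\RG(\overline\bY,k)
\otimes^{\mathbb L}_{kD}k$$
has total cohomology of dimension at most $|N_{\bG^F}(\bL)/\bL^F|$.
\end{thm}

\subsection{A twisted trace}
We denote pull-back by substitution of variables, and direct image with compact
support by $\int$. The identities in this subsection are instances of base change
and the projection formula. We ignore shifts which do not depend on the objects
involved. Let $\bB_L=\bB\cap\bL$ and
$$\cM=D^b_c\big(\bB\backslash(\bG/\bU\times^{\bL}\bU\backslash\bG)/\bB,\,k\big),$$
with $\cH$ acting by convolution on the left. The sheaves on the closed substack
where the first variable lies in $\bP_I$ form a copy of $\cH$. Let
$\ev:\cM\to\cH$ be restriction to it. For $a,b\in\cH$, let $a\otimes b$ be $a$
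applied to the direct image of $b$ from this substack. Thus
$$(a\otimes b)(g,h)=\int_{m\in\bL/\bB_L}a(gm)\,b(m^{-1}h).$$
These objects generate $\cM$, as one sees by stratifying the first variable by
the double cosets $\bB x\bP_I$. For $u\in\cH_I$ and a braid $d$ we have
\begin{equation}\label{eq:M}
\begin{gathered}
au\otimes b\cong a\otimes ub,\qquad \ev(a\otimes b)\cong\pr_I(a)\,b,\\
\Hom(X,d\otimes b)=\Hom(\ev(d^{-1}X),b).
\end{gathered}
\end{equation}
Define $\cC\in\cM$ by $\cC(g,h)=\int_{v\in\bU}\one(gvh)$. Then
$(z\cC)(g,h)=\int_{v\in\bU}z(gvh)$, and so
\begin{equation}\label{eq:cas}
\ev(z\cC)\cong z\qquad(z\in\cH).
\end{equation}
Finally, define an exact functor $\tau:\cM\to D^b(k\bL^F)$ by
$$\tau(X)=\int_{(g,h)\in\bB\backslash\bG\times\bG/\bB}
X(g,h)\,\nabla_w\big(h^{-1}\dot wF(g)^{-1}\big).$$
Here $m\in\bL^F$ acts by $(g,h)\mapsto(gm^{-1},mh)$. For $u\in\cH_I$ put
$R(u)=\int_{m\in\bL/\bB_L}u(m^{-1}F_L(m))$. In particular
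$R(\one)=k[\bL^F/\bB_L^F]$.

\begin{lem}\label{lem:tau}
We have $\tau(a\otimes b)\cong R(\pr_I(b\,\psi(a)))$ and
$$\tau(\cC)\cong\RG_c(\bY,k)\otimes^{\mathbb L}_{k\bG^F}\RG(\bY/\bB_L^F,k).$$
\end{lem}

\begin{proof}
Put $c=b\nabla_wF_*(a)$. Substituting $(gm^{-1},mh)$ for $(g,h)$, and using that
$F$ is a universal homeomorphism, we get
$$\tau(a\otimes b)=\int_{m\in\bL/\bB_L}c\big(m^{-1}F_L(m)\dot w\big).$$
Since $w\phi(I)=I$, we have $\bB w\bB\subseteq\bU\dot w\bB$. As $c$ is left
$\bU$-equivariant, the sheaf $m\mapsto c(m\dot w)$ on $\bL$ is
$\pr_I(c\Delta_{w^{-1}})=\pr_I(b\,\psi(a))$.

For $\cC$, integration over $h$ gives
$\tau(\cC)=\int_{v\in\bU}\mathcal R(v\dot w)$, where
$$\mathcal R(y)=\int_{g\in\bB\backslash\bG}\nabla_w\big(gyF(g)^{-1}\big).$$
The sheaf $\mathcal R$ is equivariant for $F$-conjugation on $\bG$. By Lang's
theorem it corresponds to the complex of $k\bG^F$-modules $\mathcal R(1)$. The
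Lang map is smooth, so $\mathcal R(1)$ is the cohomology, without supports, of
the variety $\{g\bB\mid g^{-1}F(g)\in\bB w\bB\}=\bY/\bB_L^F$. The preimage of
$\bU\dot w$ under the Lang map is a $\bG^F$-torsor over $\bU\dot w$, and it is
an affine space bundle over $\bY$. This gives the second formula.
\end{proof}

\subsection{Proof of the bound}
Consider the pairs $j=(x,v)$, where $x\in\Xi$ and $v\in W_I$ is minimal in
$vW_{J(x)}$. Order them totally, by increasing level, and for the same $x$ by
decreasing $l(v)$. Put $E_j=\Delta_vE_x$ and $d_j=\Delta_vd_x$. We claim that
\begin{equation}\label{eq:tri}
\pr_I(d_j^{-1}E_i)\cong\begin{cases}
\one&\text{if }i=j,\\
0&\text{if $i<j$, or if $i,j$ have equal levels and distinct $x$.}
\end{cases}
\end{equation}
By Corollary~\ref{cor:E} and Lemma~\ref{lem:orth}(b), we may replace $E_x$ by
$c_x$. Then Lemma~\ref{lem:orth} gives the claim, once we know that
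$\pr_{J(x)}(\Delta_{v'}^{-1}\Delta_v)=0$ for $(x,v)<(x,v')$. This follows from
(H3), since $\Hom(\Delta_{vu},\Delta_{v'}[n])=0$ for all $u\in W_{J(x)}$.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $\cM_j$ be generated by the $E_i\otimes b$ with $i\le j$ and $b\in\cH$. By
(T) and (H2), the $E_j\cH_I$ generate $\cH$. So the last $\cM_j$ is $\cM$.

The cone of $E_j\to d_j$ lies in $\cD_{>t}$, where $t$ is the level of $j$. Hence
\eqref{eq:M} and Lemma~\ref{lem:orth}(b) give, for $X\in\cM_j$,
$$\Hom(X,E_j\otimes b)=\Hom(X,d_j\otimes b)=\Hom(\ev(d_j^{-1}X),b).$$
So $\ev(d_j^{-1}\,\cdot\,):\cM_j\to\cH$ is left adjoint to $E_j\otimes-$. By
\eqref{eq:tri} it kills $\cM_{j-1}$, and its composite with $E_j\otimes-$ is
isomorphic to the identity. The counit is then an isomorphism, by a general
property of adjunctions \cite[A1.1.1]{Jo02}. Therefore the cone of the unit
$X\to E_j\otimes\ev(d_j^{-1}X)$ lies in $\cM_{j-1}$, as it does for the
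generators. It follows that $\cC$ is an iterated extension of objects
$E_j\otimes b_j$, one for each $j$.

Apply $\ev(d_j^{-1}\,\cdot\,)$. By \eqref{eq:cas} and \eqref{eq:tri}, $d_j^{-1}$
is an iterated extension of $b_j$ and the $\pr_I(d_j^{-1}E_i)b_i$ with $i>j$. Let
$j=(x,v)$ have level $t$, and let $\cD^\vee_{>t}$ be generated by the
$\cH_Id_y^{-1}\cH_I$ with $t(y)>t$. Descending induction on $j$ shows that
$$b_j\in\langle\cH_Id_x^{-1}\cH_I,\ \cD^\vee_{>t}\rangle .$$
If $x$ normalises $W_I$, then $v=1$ is the only choice, and $b_j\cong d_x^{-1}$
modulo $\cD^\vee_{>t}$.

By Lemma~\ref{lem:rot}(a), $\psi$ preserves $\cA_{<t}$ and $\cA_{\le t}$. So by
Lemma~\ref{lem:orth}(b), in computing $\pr_I(b_j\psi(E_j))$ we may replace $E_x$
by $c_x$ and work modulo $\cD^\vee_{>t}$ in the first factor. The result lies in
the subcategory generated by
$\pr_I(\cH_Id_x^{-1}\cH_Ic_{x^\natural}\cH_I)$. It is zero unless the double
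coset of $x$ is fixed by $\natural$. If it is fixed, then $x$ normalises $W_I$ by
Lemma~\ref{lem:rot}(b), and the result is $\pr_I(d_x^{-1}c_x)\cong\one$.

By Lemma~\ref{lem:tau}, $\tau(\cC)$ is thus an iterated extension of
$|N_{\bG^F}(\bL)/\bL^F|$ shifted copies of $k[\bL^F/\bB_L^F]$. Each copy has
one-dimensional $L'$-invariants, as $D\le\bB_L^F$. On the other hand,
$\bY/\bB_L^F\to\bY/\bL^F=\overline\bY/D$ is a finite \'etale cover of degree prime
to $\ell$, and $D$ acts freely on $\overline\bY$. So the complex in the theorem
is, up to shift, a direct summand of the $L'$-invariants of $\tau(\cC)$.
\end{proof}

\section{An equivariant derived equivalence}\label{sec:final}

Let $S$ be as in Theorem~\ref{lie}. Write $S=\bG_1^{F_1}/Z(\bG_1^{F_1})$ with
$\bG_1$ simple and simply connected. We use the following facts from the Sylow
theory of \cite{BM92}, see \cite[\S2]{Ma14}. The centre has order prime to
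$\ell$, and $\ell$ divides just one cyclotomic factor of the order polynomial.
If $\bS$ is a Sylow torus for that factor, then $D=\bS^{F_1}_\ell$ is a Sylow
$\ell$-subgroup and $C_{\bG_1}(D)=C_{\bG_1}(\bS)$. For Suzuki and Ree groups the
cyclotomic factors are taken over $\mathbb Z[\sqrt p]$.

\subsection{Restriction of scalars}
By \cite[\S2.5]{GLS}, $\Aut(S)=(\bG_1)_{\mathrm{ad}}^{F_1}\rtimes\Gamma$, where
$\Gamma$ is induced by field and graph endomorphisms commuting with $F_1$. Let
$m=|\Gamma|_\ell$. As $\ell\ge5$, we can write $F_1=F_0^m$, where $F_0$ is a
Steinberg endomorphism which commutes with these endomorphisms and induces a
generator of the Sylow $\ell$-subgroup of $\Gamma$. Put
$$\bG=\bG_1^m,\qquad F(g_1,\dots,g_m)=(F_0g_m,F_0g_1,\dots,F_0g_{m-1}).$$
The first projection identifies $\bG^F$ with $\bG_1^{F_1}$. The cyclic shift
$\sigma(g_1,\dots,g_m)=(g_2,\dots,g_m,g_1)$ has order $m$, commutes with $F$, and
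induces $F_0$ on $\bG^F$. Therefore
$$A_0=\bG_{\mathrm{ad}}^F\rtimes\langle\sigma\rangle$$
is a normal subgroup of $\Aut(S)$ of $\ell'$-index which acts on $\bG$ by
algebraic automorphisms. Letting the field and graph endomorphisms act
diagonally, we see that every automorphism of $S$ is induced by a bijective
endomorphism of $\bG$ which commutes with $F$ and normalises $A_0$.

\begin{lem}\label{lem:K}
For suitable $\zeta$ and $D$, the group $\bL=C_\bG(D)$ is a minimal $\zeta$-split
Levi subgroup. There is a normal subgroup $K\le A_0$ of $A_D$, of $\ell'$-index
and containing $C_S(D)$, which fixes $\mathsf E$ pointwise.
\end{lem}

\begin{proof}
Write $|\bG_1^{F_0}|=q^r\prod_i(q^{d_i}-\epsilon_i)$, where the $\epsilon_i$ have
order dividing $6$. The order of $\bG_1^{F_1}$ is obtained by replacing $q$ and
the $\epsilon_i$ by their $m$-th powers. As $m$ is a power of $\ell$, the prime
$\ell$ divides $|\bG_1^{F_0}|$. Hence there is a Sylow torus $\bS$ for $F_0$,
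belonging to a root of unity $\zeta$ of $\ell'$-order, with $\ell$ dividing
$|\bS^{F_0}|$. Replacing $\zeta$ by its inverse if necessary, we have
$\zeta=e^{-i\vartheta}$ with $0\le\vartheta\le\pi$.

The conditions $\zeta^{d_i}=\epsilon_i^{\pm1}$, which determine $\dim\bS$, are
unchanged by taking $m$-th powers. So $\bS$ is also a Sylow torus for $F_1$,
belonging to $\zeta^m$. Take $D=\bS^{F_1}_\ell$. Then $\bL=C_{\bG_1}(\bS)^m$.

Let $(\mu_1,\dots,\mu_m)$ be a $\zeta$-eigenvector for an $F$-stable maximal
torus of $\bL$. Then $\mu_1$ is a $\zeta^m$-eigenvector for $F_1$, so it lies in
$Y(\bS)\otimes\CC$ by maximality of $\bS$. There the finite order part of $F_0$
has $\ell'$-order, so it multiplies $\mu_1$ by $\zeta$. This forces
$\mu_1=\dots=\mu_m$. Thus all such eigenvectors lie in $\mathsf E$, and $\sigma$
fixes $\mathsf E$ pointwise. A root vanishing on $\mathsf E$ also vanishes on its
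Galois conjugates, and hence is a root of $\bL$. So $\bL=\bL_\la$ for generic
$\la\in\mathsf E$, and $\bL$ is minimal.

Let $K$ be the kernel of $N_{A_0}(D)$ on $\mathsf E$. It is normal in $A_D$ and
equals $C_{\bG_{\mathrm{ad}}^F}(D)\langle\sigma\rangle$. Its index is prime to
$\ell$, because $D$ is an abelian Sylow subgroup of $\bG_{\mathrm{ad}}^F$.
\end{proof}

As $D$ is a central Sylow subgroup of $\bL^F$, we have $\bL^F=D\times L'$ with
$L'$ an $\ell'$-group containing $Z(\bG^F)$. Let $\la\in\mathsf E$ be admissible
with $\bL_\la=\bL$. Then $K$ stabilises $\bP_\la$. So $S\rtimes K$ acts on
$\overline\bY_\la=\bY_\la/L'$, with $S$ acting by translations and $K$ by
automorphisms.

\begin{lem}\label{lem:indep}
Up to homotopy, the complex of $\cO[S\rtimes K]$-modules
$C=\GG_c(\overline\bY_\la)$ does not depend on $\la$. In particular it is
$A_D$-invariant.
\end{lem}

\begin{proof}
Suppose first that $\vartheta=0$. Then $\bY_\la=\bG^F/\bU_\la^F$. Right
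multiplication by the idempotent of $\bU_{\la'}^F$ gives an isomorphism to the
permutation module for $\la'$, by \cite{HL94}. It commutes with $K$.

Now let $\vartheta>0$. The $\mu\in\mathsf E$ with $\bL_\mu=\bL$ form a connected
set. So we may pass from one choice of $\la$ to another by crossing one real
hyperplane $\re\alpha=0$ at a time. At a crossing point $\mu$, the curve
$e^{-i\theta}\mu$ crosses the same hyperplane. It therefore suffices to compare
$\la$ and $\la'=e^{-i\ka}\la$, with $0<\ka<\vartheta$.

Put $\bU_1=\bU_\la$, $\bU_2=\bU_{\la'}$, $\bU_3=F(\bU_1)$ and $\bU_4=F(\bU_2)$.
As $\vartheta\le\pi$, we have $\bU_1\cap\bU_3\le\bU_2$ and
$\bU_2\cap\bU_4\le\bU_3$. Hence projection to the first coordinate identifies
$\bY_\la$ and $\bY_{\la'}$ with
\begin{gather*}
\{(g_1\bU_1,g_2\bU_2)\mid g_1^{-1}g_2\in\bU_1\bU_2,\ g_2^{-1}F(g_1)\in\bU_2\bU_3\},\\
\{(g_2\bU_2,g_3\bU_3)\mid g_2^{-1}g_3\in\bU_2\bU_3,\ g_3^{-1}F(g_2)\in\bU_3\bU_4\}
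\end{gather*}
(cf.\ \cite{DM14}). The map $(g_1,g_2)\mapsto(g_2,F(g_1))$ is a universal
homeomorphism between these. It commutes with $\bG^F$, $\bL^F$ and $K$.

Finally, let $a\in A_D$ be induced by a bijective endomorphism $\tilde a$ as
above. Then $\tilde a$ stabilises $\bL$ and $\mathsf E$, and maps $\bY_\la$ to
$\bY_{\tilde a\la}$ compatibly with the action of $a$ on $S\rtimes K$.
\end{proof}

\subsection{The tilting complex}

\begin{proof}[Proof of Theorem~\ref{lie}]
We first extend a summand of $C$. The fixed points of $\Delta D$ on
$\overline\bY_\la$ are $\bL^F/L'\cong D$. So $\Br_{\Delta D}C\simeq kD$, which is
indecomposable. Let $C_0$ be the unique indecomposable summand of $C$ with
$\Br_{\Delta D}C_0\simeq kD$. By Lemma~\ref{lem:indep} it is $A_D$-invariant.

The endomorphism ring of $\Ind_{S\rtimes K}^{S\rtimes A_D}C_0$ is therefore a
crossed product of $A_D/K$ over the local ring $\End(C_0)$. The Brauer
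construction gives a graded homomorphism from it to the endomorphism ring of
$\Ind_{C_S(D)\rtimes K}^{C_S(D)\rtimes A_D}kD$. This is a crossed product over a
local algebra with residue field $k$. Modulo the graded radicals we obtain an
isomorphism of twisted group algebras of $A_D/K$. The second one is untwisted,
because $C_S(D)\rtimes A_D$ acts on $D$ by translations and automorphisms. As
$|A_D/K|$ is prime to $\ell$, we can lift the idempotent of the trivial module.
It cuts out a complex $X$ of $\ell$-permutation $\cO[S\rtimes A_D]$-modules which
extends $C_0$. By \eqref{eq:br}, $X$ satisfies part (2) of (E).

Put $N=N_S(D)$ and $B=B_0(N)=\cO[N/O_{\ell'}(C_S(D))]$. Then $X$ is a complex of
$(\cO S,B)$-bimodules. Its terms are projective on both sides, since $S$ acts on
$\overline\bY_\la$ with stabilisers of $\ell'$-order and $D$ acts freely.
Consider the map of complexes of $(B,B)$-bimodules
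$$\iota:B\longrightarrow\cE=\End^\bullet_{\cO S}(X).$$
By \eqref{eq:br}, $\Br_{\Delta D}(\iota)$ is a homotopy equivalence $kD\to kD$.
Both $B$ and $\cE$ are self-dual, so we have a dual map $\iota^\vee:\cE\to B$
with the same property. Thus $\iota^\vee\iota$ is an element of the local ring
$Z(B)$ with invertible Brauer image, and it is a unit. Hence
$\cE\cong B\oplus\cE'$ for some complex $\cE'$.

As a complex of $(\cO D,\cO D)$-bimodules, $\cE$ is a summand of
$\End^\bullet_{\cO S}(C)$. By Poincar\'e duality and Theorem~\ref{thm:bound}, the
derived tensor product of $\cE$ with $k$ over $\cO D$, on one of the two sides,
has total cohomology of dimension at most
$$|N_{\bG^F}(\bL)/\bL^F|=|N/C_S(D)|.$$
The summand $B$ is free of exactly this rank over $\cO D$. So the derived tensor
product of $\cE'$ with $k$ vanishes. As $\cO D$ is local, $\cE'$ is acyclic.

Thus $X\otimes_B-$ is fully faithful on $D^b(B)$. Its left and right adjoints
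coincide, since both algebras are symmetric. Its image is therefore a direct
factor of $D^b(\cO S)$, and it is indecomposable. So it is the derived category
of one block of $\cO S$. By (2), the Euler characteristic of
$k\otimes_{\cO S}X$ is $\pm1$ modulo $\ell$, so this block is $B_0(S)$.
Replacing $X$ by its component in $B_0(S)$, we obtain (E).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$ be a non-abelian composition factor of $N$ of order divisible by $\ell$.
Its Sylow $\ell$-subgroups are abelian. If $S$ is of Lie type in characteristic
$\ell$, this forces $S\cong\PSL_2(\ell^n)$, and $n=1$ by assumption. The
alternating groups of degrees $5$ and $6$ are $\PSL_2(4)$ and $\PSL_2(9)$. So by
the classification of finite simple groups and our assumptions, $S$ is covered by
Lemma~\ref{lem:known} or by Theorem~\ref{lie}. Proposition~\ref{prop:red}
completes the proof.
\end{proof}

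\end{document}
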